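\documentclass[a4paper,10pt]{article}
\usepackage{amsmath,amssymb,amsthm,geometry}
\numberwithin{equation}{section}
\newtheorem{lem}{Lemma}[section]
\newtheorem{teo}[lem]{Theorem}
\newtheorem{prop}[lem]{Proposition}
\newcommand{\im}{\mathrm{i}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\sB}{\mathsf{B}}
\newcommand{\sT}{\mathsf{T}}
\newcommand{\sJ}{\mathsf{J}}
\newcommand{\tM}{\mathtt{M}}
\newcommand{\pa}{\partial}
\newcommand{\av}[1]{\langle #1\rangle}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\sgn}{sgn}

\title{\bf Benjamin--Feir instability of deep-water Stokes waves\\
at every amplitude, and its infinite recurrence}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine which Stokes waves in deep water are unstable to long-wave perturbations, along the whole branch that leads from the flat surface to the wave of greatest height. A wave with speed $c$, momentum $I$ and energy $E$ is Benjamin--Feir unstable if and only if
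$0<I^2\,dc/dI\le cI-\frac{24}{25}E$, or $dI=0$.
We prove that the instability is lost and regained infinitely many times. It is lost when the unstable bands detach from the origin, as Lighthill's modulation theory suggested in 1967. It returns at extrema of the speed, in the form of a new closed figure ``8'' whose shape we compute. This proves the recurrence of the figure ``8'' conjectured by Deconinck, Dyachenko and Semenova. Infinitely many intervals of the branch consist of waves that are modulationally stable in every horizontal direction. The proofs use no expansion in the amplitude and no numerical computation.\end{abstract}

\tableofcontents

\section{Introduction}

The periodic traveling gravity waves of a given wavelength in deep water, or Stokes waves, form a branch that starts at the flat surface and ends at a wave with corners of $120^\circ$. Benjamin and Feir \cite{BF} found that the waves at the beginning of this branch are destabilized by long modulations. This was proved by Bridges--Mielke \cite{BrM} in finite depth and by Nguyen--Strauss \cite{NS} in deep water. Berti, Maspero and Ventura \cite{BMV1} then showed that the unstable eigenvalues trace a closed figure ``8''. Related results cover the figure ``8'' in finite depth \cite{BMV2}, high-frequency instabilities \cite{BCMV}, three-dimensional perturbations \cite{CNS,BMR} and nonlinear instability \cite{ChS}. All of them assume that the amplitude is small.

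The behavior at finite amplitude is very different, and it has been known through formal and numerical work. Lighthill \cite{Li} applied Whitham's modulation theory \cite{Wh} to an interpolated Lagrangian and predicted that the instability stops at a steepness near $0.34$. Longuet-Higgins \cite{LH} confirmed this by computing the spectrum. Recent computations close to the highest wave \cite{DDLS,DDS} show that a figure ``8'' comes back when the speed passes an extremum, and then disappears again; see \cite{BDSD} for computations in finite depth. Deconinck, Dyachenko and Semenova \cite{DDS} conjectured that this cycle repeats forever. Dyachenko, Marangell and Pelinovsky \cite{DMP} have studied the bifurcations involved by normal forms and numerical computation. To our knowledge, the literature contains no proof that even one of these transitions occurs.

\smallskip
We take gravity $1$ and period $2\pi$. We shall see that the Stokes branch is an analytic curve with a parameter $s\in(0,\infty)$, the flat surface being $s\to0$. A dot denotes $d/ds$. Let $c$ be the speed of the wave, and let $I$ and $E$ be its horizontal momentum and its energy per unit length. Put
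\begin{equation}\label{gamma}
\gamma:=\frac{\dot c}{\dot I}\in\bR\cup\{\infty\},\qquad
\gamma_*:=\frac{25\,cI-24E}{25\,I^2}.
\end{equation}
We prove that $\dot c$ and $\dot I$ never vanish together and that $\gamma_*>0$.

The growth rates of the perturbations with Floquet exponent $\mu$ are the eigenvalues of the operator $\cL_\mu$ in \eqref{Lmu}. We call a wave \emph{Benjamin--Feir unstable} if, for every small $\mu>0$, the operator $\cL_\mu$ has an eigenvalue with positive real part, which tends to $0$ with $\mu$. We call it \emph{Benjamin--Feir stable} if, for every small $\mu$, all the eigenvalues in a fixed disc around $0$ are purely imaginary.

\begin{teo}[Criterion]\label{thm:crit}
A wave of the Stokes branch is Benjamin--Feir unstable if
$$0<\gamma\le\gamma_*\qquad\text{or}\qquad\gamma=\infty .$$
In all other cases it is Benjamin--Feir stable.
\end{teo}

\begin{teo}[Infinite recurrence]\label{thm:rec}
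There is a sequence $0<b_0<d_0<a_1<b_1<d_1<a_2<\dots$, tending to infinity, with the following properties.
\begin{enumerate}
\item[(i)] At $a_j$ the speed has a strict local extremum. The waves just before $a_j$ are Benjamin--Feir stable. For $s$ just after $a_j$ there is $\underline\mu=\gamma+O(\gamma^2)>0$ such that $\cL_\mu$, for $0<\mu<\underline\mu$, has two eigenvalues
\begin{equation}\label{eight}
\lambda_1^\pm=\frac{\im c\mu}2\big(1+O(\gamma)\big)\pm\frac52\,I\mu\sqrt{\gamma_*(\underline\mu-\mu)}\,\big(1+O(\gamma)\big),
\end{equation}
with real remainders. Together with their complex conjugates they trace a closed figure ``8''.
\item[(ii)] The waves just before $b_j$ are Benjamin--Feir unstable, and those just after $b_j$ are Benjamin--Feir stable. For the latter the unstable band has left the origin: it starts at a Floquet exponent $\mu=\frac{25}4(\gamma-\gamma_*)(1+o(1))>0$.
\item[(iii)] At $d_j$ the momentum and the energy have strict local extrema. This wave is Benjamin--Feir unstable, while all the other waves near it are Benjamin--Feir stable.
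\end{enumerate}
\end{teo}

Several comments are in order.

\smallskip
1. The strict inequalities $0<\gamma<\gamma_*$ say that Whitham's modulation equations are elliptic \cite{Li,Ha}. Theorem \ref{thm:crit} therefore justifies this formal criterion at every amplitude. It also settles the borderline cases $\gamma=0,\gamma_*,\infty$, which those equations cannot decide.

2. The point $b_0$ gives a proof of restabilization. It lies before the first extremum of the energy, in agreement with \cite{Li,LH}. The extrema of the energy are also the points where co-periodic instabilities were found to appear by Tanaka \cite{Ta} and Saffman \cite{Sa}.

3. The figures ``8'' in \eqref{eight} differ in shape from the first one. At a small amplitude $\epsilon$ the growth rate is close to $\frac\mu8\sqrt{8\epsilon^2-\mu^2}$, and the loop is closed by dispersion \cite{BMV1}. In \eqref{eight} it is closed by the mean flow that the modulation induces. This is the finite-amplitude counterpart of Dysthe's nonlocal term \cite{Dy}.

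4. Theorem \ref{thm:full} gives a single explicit formula for the eigenvalues near zero at every wave with $\dot I\ne0$. Up to the order that we compute, it involves only $c$, $I$, $E$ and $\gamma$.

5. Theorem \ref{thm:obl} treats oblique modulations. It shows that the waves just after each $b_j$ are stable to long waves in every direction.

6. Stability always refers here to small Floquet exponents and to eigenvalues near zero. We make no claim about the rest of the spectrum. We also do not prove that the points in Theorem \ref{thm:rec} are the only transitions.

\smallskip
Two obstacles separate these results from the small-amplitude theory. The wave is not known explicitly, so the reduced spectral problem has to be computed from exact identities. Moreover the resulting criterion is useful only if one knows which values $\gamma$ takes. For this we start from Plotnikov's theorem that the Morse index is unbounded \cite{Pl,BDT}. That theorem leaves open whether the index changes at turning points or at secondary bifurcations. We exclude the second possibility by an argument on nodal domains, related to those used for sloshing modes in \cite{KKM}. It follows that the tangent to the curve $(I,c)$ makes infinitely many turns, as the matched asymptotics of Longuet-Higgins and Fox \cite{LHF} predicted.

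For local dispersive equations, modulational criteria valid at any amplitude have been proved, among others, by Bronski--Johnson \cite{BJ} and Benzoni-Gavage--Noble--Rodrigues \cite{BNR}. We share with them the idea of obtaining correctors by differentiating the family of waves.

\section{The Benjamin--Feir spectrum along the Stokes branch}

We write $\av f$ for the mean of a $2\pi$-periodic function, and $(f,g):=\av{f\bar g}$. Let $D:=-\im\pa_x$ and $\cH:=\im\sgn D$, so that $\pa_x\cH=-|D|$. Let $\Pi_0f:=\av f$.

\medskip\noindent{\bf The Stokes waves.}
We describe the fluid domain by a conformal map $z(w)$ of the lower half-plane, $w=x+\im y$. The map is holomorphic near $\{y\le0\}$, the difference $z-w$ is bounded and $2\pi$-periodic, $z(-\bar w)=-\overline{z(w)}$, and $\Re z'>0$. The elevation of the surface is $\eta(x):=\Im z(x)$, and $z'=1+|D|\eta+\im\eta'$ on the real line. Set
$$U:=c/z'=u+\im v,\qquad p:=|U|^2/c .$$
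In the frame of the wave the velocity of the fluid is $(-u,v)$. A \emph{Stokes wave} is a pair $(\eta,c)$ with $c>0$ and $\eta'<0$ on $(0,\pi)$ that satisfies Bernoulli's condition
\begin{equation}\label{bern}
F(\eta,c):=\tfrac12|U|^2+\eta-\tfrac12c^2=0\qquad\text{on }y=0 .
\end{equation}
On the real line we have
\begin{equation}\label{uv}
u=p(1+|D|\eta),\qquad v=-p\eta'=\cH u,\qquad |D|u=-v',\qquad |D|v=u' .
\end{equation}
In particular $cv=-(c^2\eta-\eta^2)'$, whence $c(u-c)=-|D|(c^2\eta-\eta^2)$. Comparing with the first identity in \eqref{uv} gives Babenko's equation
\begin{equation}\label{bab}
c^2|D|\eta=\eta+\eta|D|\eta+\tfrac12|D|\eta^2 .
\end{equation}
Its mean says that $J:=\av{\eta|D|\eta}=-\av\eta$. The momentum and the energy are
$$I=cJ,\qquad E=\tfrac12c^2J+\tfrac12\av{\eta^2(1+|D|\eta)} .$$
Testing \eqref{bab} with $\dot\eta$ and with $\eta$ gives the classical relations $\dot E=c\dot I$ and $\av{\eta^2}=6E-5cI$. Hence
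\begin{equation}\label{beta}
\beta:=\tfrac54cI-\av{\eta^2}=\tfrac{25}4I^2\gamma_* .
\end{equation}

The linearization of \eqref{bern} is governed by Plotnikov's operator
\begin{equation}\label{A}
A:=|D|-Q,\qquad Q:=\frac1{pU}+\im\frac{U'}U .
\end{equation}
The function $Q$ is even. It is real, because $|U|^2\Im Q=\eta'+\frac12(|U|^2)'=0$. The \emph{Morse index} $\mathsf n$ of the wave is the number of negative eigenvalues of $A$ on even periodic functions. The next theorem is the only global result on Stokes waves that we take from the literature.

\begin{teo}[Buffoni--Dancer--Toland \cite{BDT}, after Plotnikov \cite{Pl}; see also \cite{BT}]\label{thm:BDT}
There is a continuous path of Stokes waves which starts with the small waves $\eta=\epsilon\cos x+O(\epsilon^2)$, $c=1+\frac12\epsilon^2+O(\epsilon^3)$, and along which $2\eta(0)/c^2\to1$. The Morse index is unbounded on this path.
\end{teo}

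We call the image of this path the \emph{Stokes branch}. The following two facts are proved in Section \ref{sec:steady} and Appendix \ref{app}.

\begin{prop}\label{prop:branch}
The Stokes branch is a regular analytic curve, parametrized by $s\in(0,\infty)$, on which $\dot I+\im\dot c\ne0$. The continuous argument $\Theta(s)$ of $\dot I+\im\dot c$ with $\Theta(0^+)=\pi/4$ satisfies $\limsup_{s\to\infty}\Theta(s)=+\infty$.
\end{prop}

\begin{lem}\label{lem:beta}
Every Stokes wave satisfies $Q>0$ and $\beta>0$.
\end{lem}

\noindent{\bf The linearized operator.}
We linearize the water wave equations in the frame of the wave, pass to Alinhac's good unknown, and use the conformal variable $x$. These steps are carried out in \cite{NS} and \cite[Section 2]{BMV1}, and they do not depend on the size of the wave. For perturbations $e^{\lambda t+\im\mu x}h(x)$ with $h$ periodic, they lead to the problem $\cL_\mu h=\lambda h$, where
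\begin{equation}\label{Lmu}
\cL_\mu:=\begin{pmatrix}(\pa_x+\im\mu)\circ p&|D+\mu|\\-a&p\,(\pa_x+\im\mu)\end{pmatrix},\qquad
a:=\frac{1-pv'}{1+|D|\eta}=p^2Q .
\end{equation}
The last equality is the imaginary part of $U'+\im QU=\im/p$. Our $p$ and $a$ are the functions called $1+p_\epsilon$ and $1+a_\epsilon$ in \cite{BMV1}. The spectrum of $\cL_{-\mu}$ is conjugate to that of $\cL_\mu$, so we take $\mu\ge0$ small. Then
$$|D+\mu|=|D|+\mu\sgn D+\mu\Pi_0,$$
and $\cL_\mu$ is the restriction of a family that is analytic in $(\mu,s)$.

Since $p>0$, the operator $\cL_\mu-\lambda:H^1\to L^2$ is Fredholm of index zero. It is injective when $\Re\lambda$ is large. To see this, pair the two equations with $ah_1$ and $(1+|D+\mu|)h_2$, take real parts, and use $a>0$. The spectrum therefore consists of isolated eigenvalues of finite multiplicity.

\medskip\noindent{\bf Notation.} The symbol $r(\mu^2)$ stands for $\mu^2$ times a real-valued analytic function of $(\mu,s)$.

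\begin{teo}[The four eigenvalues near zero]\label{thm:full}
Suppose that $\dot I(s_0)\ne0$. For $s$ near $s_0$ and small $\mu\ge0$, the operator $\cL_\mu$ has exactly four eigenvalues in a fixed disc around $0$. Two of them, $\lambda_0^\pm=\pm\im\sqrt\mu+O(\mu)$, are purely imaginary. The other two are
\begin{equation}\label{lambda1}
\lambda_1^\pm=\im\mu\Big(\frac c2-\frac52I\gamma+I\mu+r(\mu^2)\Big)\pm I\mu\sqrt{\Delta(\mu,s)},
\end{equation}
where
\begin{equation}\label{Delta}
\Delta(\mu,s)=(\gamma-\mu)\Big(\frac{25}4(\gamma_*-\gamma)+\mu\Big)+r(\mu^2).
\end{equation}
\end{teo}

For a small wave $\gamma\to1$, $I\sim\epsilon^2/2$ and $\beta\sim\epsilon^2/8$. Thus $\lambda_1^\pm\approx\frac{\im\mu}2\pm\frac{\mu\epsilon}{2\sqrt2}$ as $\mu\to0$, in agreement with \cite{NS,BMV1}. The remainders are uniform on compact subsets of $\{s>0:\dot I\ne0\}$.

\medskip\noindent{\bf Oblique perturbations.}
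If the perturbation also has a wave number $\ell$ along the crests, then $|D+\mu|$ in \eqref{Lmu} is replaced by the operator $N_{\mu,\ell}\phi:=\Phi_y|_{y=0}$, see \cite{CNS}. Here $\Phi$ is periodic in $x$, decays as $y\to-\infty$, and solves
\begin{equation}\label{N}
\big((\pa_x+\im\mu)^2+\pa_y^2\big)\Phi=\ell^2|z'|^2\Phi,\qquad\Phi|_{y=0}=\phi .
\end{equation}
Write $(\mu,\ell)=\kappa(\cos\vartheta,\sin\vartheta)$ with $\kappa>0$, and let $X:=\int_{-\infty}^0\av{(u-c)^2|z'|^2}\,dy>0$.

\begin{teo}[Oblique modulations]\label{thm:obl}
Fix a wave with $\gamma\ne0,\infty$. For small $\kappa$ there are exactly four eigenvalues near $0$. Two are purely imaginary. The other two are, uniformly in $\vartheta$,
$$\im\mu\Big(\frac c2-\frac52I\gamma\Big)\pm\kappa\sqrt{\gamma\Big(\frac{25}4I^2(\gamma_*-\gamma)\cos^2\vartheta-X\sin^2\vartheta\Big)}+o(\kappa).$$
If $\gamma>\gamma_*$, all four are purely imaginary for every $\vartheta$ and all small $\kappa$.
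\end{teo}

\noindent{\bf Ideas and scheme of proof.}

\smallskip
1. \emph{The branch} (Section \ref{sec:steady}). We allow the wavelength to vary too. An infinitesimal steady variation of a Stokes wave then turns out to be determined by its values at a crest and at the next trough. So these variations form a space of dimension at most two. Scaling accounts for one dimension, which leaves one for a fixed wavelength. Hence there is no secondary bifurcation, and the Morse index counts the half-turns of $(\dot I,\dot c)$.

2. \emph{The reduction} (Section \ref{sec:red}). Where $\dot c\ne0$, we reduce the spectral problem to a Hermitian $2\times2$ matrix. Its quadratic part involves $A^{-1}$ on only three functions. Their preimages come from vertical translation, from scaling, and from the tangent to the branch. By parity the matrix has no cubic part, and this gives the terms of order $\mu$ in \eqref{Delta}.

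3. \emph{The eigenvalues} (Section \ref{sec:eig}). The reduced matrix is singular where $\dot c=0$, which is where the new figures ``8'' are born. However, the characteristic polynomial on the four-dimensional spectral subspace, the subspace used in \cite{BMV1}, stays analytic there. Our formulas extend by continuity.

\section{The steady linearized operator}\label{sec:steady}

We begin with some exact identities. Define
\begin{equation}\label{k}
k_0:=\frac1p,\qquad k_1:=1-\frac cp,\qquad k_2:=\frac{3c}2-u-\frac{c^2}{2p},\qquad\chi:=\Im\big(U(z-w)\big).
\end{equation}

\begin{lem}\label{lem:id}
If $\zeta$ is holomorphic, then $\psi=\Im(U\zeta)$ satisfies
\begin{equation}\label{key}
\psi_y-Q\psi=\Re(U\zeta')-\frac{\Im\zeta}p\qquad\text{on }y=0 .
\end{equation}
In particular $Av=0$, $Au=-k_0$ and $A\chi=k_2$. Moreover
\begin{equation}\label{means}
\begin{aligned}
(u,k_0)&=1,&(u,k_1)&=0,&(u,k_2)&=-J,\\
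(\chi,k_0)&=J,&(\chi,k_1)&=-2I,&(\chi,k_2)&=\av{\eta^2}-cI .
\end{aligned}
\end{equation}
\end{lem}

\begin{proof}
The left side of \eqref{key} is $\Re\big((U\zeta)'+\im QU\zeta\big)$, and $U'+\im QU=\im/p$. The particular cases are $\zeta=1$, $\zeta=\im$ and $\zeta=z-w$.

The mean of a bounded periodic holomorphic function is its limit as $y\to-\infty$. In that limit $U\to c$ and $z-w\to-\im J$. Hence $\av u=c$, $\av{u^2-v^2}=c^2$ and $\av\chi=-I$. By \eqref{bern}, $\av{u^2+v^2}=c^2+2J$, so $\av{u^2}=c^2+J$. Also $\av{u/p}=1$ by \eqref{uv}. This gives the first row of \eqref{means}.

Next, $(\chi,k_0)=-(\chi,Au)=-(k_2,u)=J$. Finally $2u\chi=\Im\big(U^2(z-w)\big)+(c^2-2\eta)\eta$, so that $\av{u\chi}=-cI-\av{\eta^2}$. The second row follows.
\end{proof}

\noindent{\bf Nodal domains.}
Let $\Sigma:=[0,\pi]\times(-\infty,0]$. Its boundary consists of the \emph{top} $\{y=0\}$ and the two \emph{sides} $\Gamma_0=\{x=0\}$ and $\Gamma_\pi=\{x=\pi\}$. We call a real function $\psi$ \emph{admissible} if it is harmonic near $\Sigma$, satisfies $\psi_y=Q\psi$ on the top, and $\nabla\psi\to(0,\alpha)$ exponentially fast as $y\to-\infty$, for some $\alpha\in\bR$.

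The function $v$ is admissible, decays exponentially, and is odd about both sides. By \eqref{uv} and the maximum principle, $v>0$ for $0<x<\pi$. By Hopf's lemma,
\begin{equation}\label{hopf}
v_x>0\ \text{ on }\Gamma_0,\qquad v_x<0\ \text{ on }\Gamma_\pi\qquad(y<0).
\end{equation}

A \emph{nodal domain} of $\psi$ is a connected component $\mathcal D$ of $\{\psi\ne0\}$ in $\Sigma$. The part of $\pa\mathcal D$ in the interior of $\Sigma$ is a locally finite union of analytic arcs, the \emph{nodal arcs}. On them the outer normal derivative $\pa_n\psi$ has the sign opposite to that of $\psi$ in $\mathcal D$, except at isolated points. If there are no nodal arcs, $\mathcal D$ contains the interior of $\Sigma$.

\begin{lem}\label{lem:nodal}
Let $\mathcal D$ be a nodal domain of an admissible function $\psi$.
\begin{enumerate}
\item[(a)] If $\mathcal D$ meets neither side, then $\psi$ is a multiple of $v$.
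\item[(b)] Suppose that $\psi>0$ in $\mathcal D$, and that $\pa_n\psi\le0$ at the points of $\mathcal D$ on the sides. If $\mathcal D$ is bounded or $\alpha\ge0$, then $\mathcal D$ meets the top.
\end{enumerate}
\end{lem}

\begin{proof}
(a) Green's formula gives $\int_{\pa\mathcal D}(v\,\pa_n\psi-\psi\,\pa_nv)=0$, with no term at infinity. The integrand vanishes on the top and on the sides, and it has a strict sign almost everywhere on the nodal arcs. So there are no nodal arcs. Thus $\psi$ has no interior zero, and it vanishes on both sides. Choose $t$ so that $\psi-tv$ has an interior zero. What we have just proved forces $\psi-tv\equiv0$.

(b) If $\alpha>0$ then $\mathcal D$ is bounded, and if $\alpha=0$ there is no flux at infinity. In all cases $\int_{\pa\mathcal D}\pa_n\psi=0$. Suppose that $\mathcal D$ misses the top. Then $\psi_y=Q\psi=0$ where $\pa\mathcal D$ touches the top, and $\pa_n\psi\le0$ on the rest of $\pa\mathcal D$. So there are no nodal arcs. Then $\psi=\psi_y=0$ on the whole top, and $\psi\equiv0$, a contradiction.
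\end{proof}

\begin{lem}\label{lem:side}
Let $\psi$ be admissible, even about a side $\Gamma$, and zero at the upper end $P$ of $\Gamma$. If every positive nodal domain meets the top, then $\psi\le0$ on $\Gamma$.
\end{lem}

\begin{proof}
We may assume that $\psi\not\equiv0$. By evenness and the boundary condition, $\nabla\psi(P)=0$. In polar coordinates at $P$, with the angle $\theta\in[0,\pi/2]$ measured from $\Gamma$, we thus have
$$\psi=\rho^k\big(C\cos k\theta+o(1)\big),\qquad k\ge2,\quad C\ne0 .$$
Let $\mathcal D_1$ be the nodal domain that contains the part of $\Gamma$ just below $P$. Let $\mathcal D_2$ be a nodal domain of the opposite sign that contains a short ray from $P$.

The domain $\mathcal D_1$ does not meet the top. Otherwise a path in $\mathcal D_1$ would join a point of $\Gamma$ just below $P$ to the top. This path would cut $\mathcal D_2$ off from both sides. By Lemma \ref{lem:nodal}(a), $\psi$ would be a multiple of $v$, which is odd about $\Gamma$.

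Now suppose that $\psi>0$ at some point of $\Gamma$. By hypothesis, a path in $\{\psi>0\}$ joins this point to the top. Since $\mathcal D_1$ misses the top, it misses this path. Hence $\mathcal D_1$ is bounded and does not reach the other side. As $\pa_n\psi=0$ on $\Gamma$, this contradicts Lemma \ref{lem:nodal}(b), applied to $\psi$ or to $-\psi$.
\end{proof}

\begin{lem}\label{lem:two}
Let $\mathcal T$ be the space of admissible functions $\psi$ that are even about $\Gamma_0$ and such that $\psi+tv$ is even about $\Gamma_\pi$ for some $t\in\bR$. If $\psi\in\mathcal T$ vanishes at $(0,0)$ and at $(\pi,0)$, then $\psi\equiv0$. In particular $\dim\mathcal T\le2$.
\end{lem}

\begin{proof}
Put $\hat\psi:=\psi+tv$. It coincides with $\psi$ on both sides. After a change of sign, $\alpha\ge0$.

Assume first that $t\le0$. On $\Gamma_\pi$ we have $\psi_x=-tv_x\le0$ by \eqref{hopf}. By Lemma \ref{lem:nodal}(b), every positive nodal domain of $\psi$ meets the top. Lemma \ref{lem:side} gives $\psi\le0$ on $\Gamma_0$. The positive nodal domains of $\hat\psi$ therefore miss $\Gamma_0$. Since $\hat\psi_x=0$ on $\Gamma_\pi$, they too meet the top. Lemma \ref{lem:side} now gives $\psi=\hat\psi\le0$ on $\Gamma_\pi$.

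If $t\ge0$, then $\pa_n\hat\psi=-tv_x\le0$ on $\Gamma_0$, and the same two steps apply in the opposite order. In both cases $\psi\le0$ on both sides.

Green's formula on $\Sigma$ gives $\int_{\Gamma_0}\psi v_x\,dy=\int_{\Gamma_\pi}\psi v_x\,dy$. By \eqref{hopf}, the left side is $\le0$ and the right side is $\ge0$. So $\psi=\psi_x=0$ on $\Gamma_0$, and $\psi\equiv0$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:branch}]
\emph{Step 1: the curve is regular.} We regard $F$ as an analytic map from an open subset of $H^3_{\rm even}\times\bR$ to $H^2_{\rm even}$. A variation $\hat\eta$ induces a bounded periodic variation $\zeta$ of $z$. Since $U$ and $1/U$ are bounded, holomorphic and symmetric, the map $\hat\eta\mapsto\varphi:=\Im(U\zeta)$ is an automorphism of $H^3_{\rm even}$. By \eqref{key},
\begin{equation}\label{dF}
dF[\hat\eta,\hat c]=-p\,(A\varphi-\hat c\,k_1).
\end{equation}
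Thus $dF$ is Fredholm of index one.

Let $(\hat\eta,\hat c)\in\ker dF$. The harmonic function $\psi:=\varphi-\hat c\,(cu+y)$ satisfies $\psi_y=Q\psi$ on the top, by Lemma \ref{lem:id}. It is analytic up to the boundary by elliptic regularity, and it is even about both sides. This defines an injective linear map from $\ker dF$ into $\mathcal T$.

Consider also the function generated by scaling,
$$\psi_*:=\Im\big(U(z-\tfrac\im2c^2)\big)-\tfrac32cy .$$
For $\zeta=z-\frac\im2c^2$ the right side of \eqref{key} equals $\frac32c$, by \eqref{bern}. So $\psi_*$ is admissible. It is even about $\Gamma_0$, and $\psi_*-\pi v$ is even about $\Gamma_\pi$. Hence $\psi_*$ belongs to $\mathcal T$ but not to the image of $\ker dF$.

By Lemma \ref{lem:two}, $\dim\ker dF=1$, and so $dF$ is onto. Near every Stokes wave the zeros of $F$ form a regular analytic curve. The branch is a connected subset of this one-dimensional manifold, and it leaves every compact set at its two distinct ends. It is therefore an open analytic arc. The speed is not constant on it, so the zeros of $\dot c$ are isolated.

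\emph{Step 2: $\dot c$ and $\dot I$ do not vanish together.} Let $\tau:=\Im(U\dot z)$. By \eqref{dF} and Lemma \ref{lem:id}, $A\tau=\dot c\,k_1$ and $(\tau,k_0)=-\dot c\,(k_1,u)=0$. Hence $(\tau,k_1)=\av\tau=-c\dot J$, that is,
\begin{equation}\label{tau}
A\tau=\dot c\,k_1,\qquad(\tau,k_1)=J\dot c-\dot I .
\end{equation}
By Step 1, $A$ is invertible on even functions if $\dot c\ne0$, and its even kernel is spanned by $\tau\ne0$ if $\dot c=0$. In the second case $k_1$ is not in the range of $A$, because $dF$ is onto. So $(\tau,k_1)\ne0$, which means that $\dot I\ne0$.

\emph{Step 3: the winding.} The Morse index is locally constant where $\dot c\ne0$. Near a zero $s_0$ of $\dot c$, let $\varkappa(s)$ be the simple even eigenvalue of $A$ that vanishes at $s_0$. Choose its eigenfunction $\varphi_s$ continuously, with $\varphi_{s_0}=\tau$. By \eqref{tau}, $\varkappa\,(\tau,\varphi_s)=\dot c\,(k_1,\varphi_s)$. So near $s_0$ the eigenvalue $\varkappa$ has the sign of $-\dot c\dot I$, and it is negative exactly when $\tan\Theta>0$. Consequently $\mathsf n-\lfloor\Theta/\pi\rfloor$ takes the same value at all points where $\dot c\ne0$.

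For small waves $\dot c/\dot I\to1$ and $\dot I>0$, so we may take $\Theta(0^+)=\pi/4$. By Theorem \ref{thm:BDT}, $\Theta$ is unbounded above.
\end{proof}

\section{Matrix reduction of the spectral problem}\label{sec:red}

We write $\lambda=\im\Omega$ and use the unknown $f=(n,\phi):=(ph_1,h_2)$. Dividing the second equation of $\cL_\mu h=\lambda h$ by $p$ and reordering, we obtain
\begin{equation}\label{pencil}
(\sB+\im\sT+\mu\Pi)f=0,
\end{equation}
where $\Pi f:=(0,\av\phi)$ and
\begin{align*}
\sB f&:=(Qn-\phi',\ n'+|D|\phi),\qquad \sJ f:=(\phi/p,\ -n/p),\\
\sT f&:=\Omega\,\sJ f+\mu\,(-\phi,\ n-\cH\phi).
\end{align*}
The operator $\sB$ is real and self-adjoint. For real $\Omega$, the operator $\sT$ is real, bounded and skew-adjoint. The reflection $(n,\phi)(x)\mapsto(-n(-x),\phi(-x))$ commutes with $\sB$ and anticommutes with $\sT$. It fixes the two orthogonal vectors
$$f_0:=(0,1),\qquad f_1:=(v,u-c).$$

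\begin{lem}\label{lem:B}
If $\dot c\ne0$, then $\ker\sB$ is spanned by $f_0$ and $f_1$. If $\dot c=0$, it is spanned by $f_0$, $f_1$ and $(\tau,-\cH\tau)$.

Let $\dot c\ne0$, let $g,G,\tilde g,\tilde G$ be real and even, and put $R:=|D|G-g$, $\tilde R:=|D|\tilde G-\tilde g$. Then, with $\sB^{-1}$ taken on $(\ker\sB)^\perp$,
\begin{equation}\label{Binv}
-\big(\sB^{-1}(g,G'),(\tilde g,\tilde G')\big)=(A^{-1}R,\tilde R)-(|D|G,\tilde G).
\end{equation}
\end{lem}

\begin{proof}
The second equation of $\sB(n,\phi)=(g,G')$ is equivalent to $\phi'=|D|(n-G)$. The first one then reads $An=R$. The odd kernel of $A$ is spanned by $v$, by Lemma \ref{lem:nodal}(a). The even kernel was found after \eqref{tau}. This gives $\ker\sB$. Finally
$$(n,\tilde g)+(\phi,\tilde G')=(n,\tilde g)-(|D|(n-G),\tilde G)=-(n,\tilde R)+(|D|G,\tilde G).\qedhere$$
\end{proof}

It is convenient to replace $\Omega$ by
$$\nu:=\tfrac12c\mu-\Omega,\qquad\text{so that}\qquad\lambda=\im\big(\tfrac12c\mu-\nu\big).$$
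We write $O_k$ for a holomorphic function of $(\nu,\mu)$ that vanishes to order $k$ at the origin. We set $1/\gamma=0$ when $\gamma=\infty$.

\begin{prop}\label{prop:M}
Fix a wave with $\dot c\ne0$. There is a $2\times2$ matrix $\tM(\nu,\mu)$, holomorphic near the origin and Hermitian for real arguments, such that for small $\mu\ge0$ the eigenvalues of $\cL_\mu$ near $0$ correspond, with multiplicity, to the zeros of $\det\tM(\cdot,\mu)$. It has the form
\begin{equation}\label{M}
\tM=\begin{pmatrix}\mu+m_{00}&m_{01}\\m_{01}&m_{11}\end{pmatrix}+O_4,
\end{equation}
where
\begin{equation}\label{m}
\begin{gathered}
m_{00}=\Big(J-\frac1\gamma\Big)\mu^2-\Big(\nu+\frac{c\mu}2\Big)^2,\qquad
m_{01}=\frac32I\mu^2-\frac{\mu\nu}\gamma,\\
m_{11}=-\frac{\nu^2}\gamma+5I\mu\nu-\beta\mu^2 .
\end{gathered}
\end{equation}
\end{prop}

\begin{proof}
We solve the component of \eqref{pencil} orthogonal to $\ker\sB$ by a Neumann series. We then test the remaining equation with $f_0$ and $f_1$. This defines $\tM$. It is a Schur complement, so it preserves self-adjointness and algebraic multiplicities.

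The operator $\Pi$ is the orthogonal projection onto $f_0\in\ker\sB$. Its only effect is to add $\mu$ to the entry $(0,0)$. The rest of $\tM$ is a power series in $\sT$. Its terms of odd degree vanish, by the reflection symmetry. Its quadratic term is
$$m_{jk}=-(\sB^{-1}\sT f_k,\sT f_j).$$

By \eqref{uv}, the vectors $\sT f_j$ have the form $(g_j,G_j')$, namely
$$\sT f_0=\big(\Omega/p-\mu,\ 0\big),\qquad\sT f_1=\big((\Omega/p-\mu)(u-c),\ \Omega\eta'\big).$$
So $G_0=0$ and $G_1=\Omega\eta$. We use $u/p=1+|D|\eta$ and $u-c=\frac c2k_1-k_2$ to write the functions $R_j=|D|G_j-g_j$ as
\begin{equation}\label{R}
R_0=\Big(\nu+\frac{c\mu}2\Big)k_0+\mu k_1,\qquad R_1=-\Omega k_1+\mu(u-c)=\nu k_1-\mu k_2 .
\end{equation}
We know that $A^{-1}k_0=-u$, $A^{-1}k_1=\tau/\dot c$ and $A^{-1}k_2=\chi$. Therefore \eqref{means} and \eqref{tau} give
$$\big((A^{-1}k_i,k_j)\big)_{i,j=0,1,2}=\begin{pmatrix}-1&0&J\\0&J-1/\gamma&-2I\\J&-2I&\av{\eta^2}-cI\end{pmatrix}.$$
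The values of $m_{00}$ and $m_{01}$ follow from \eqref{Binv} and \eqref{R}. The last entry is
$$m_{11}=\Big(J-\frac1\gamma\Big)\nu^2+4I\mu\nu+\big(\av{\eta^2}-cI\big)\mu^2-J\Big(\frac{c\mu}2-\nu\Big)^2,$$
which is the expression in \eqref{m}, by \eqref{beta}.
\end{proof}

\section{The eigenvalues near zero}\label{sec:eig}

\subsection{Waves with $\dot I\ne0$}

\begin{lem}\label{lem:four}
If $\dot I\ne0$, the eigenvalue $0$ of $\cL_0$ has algebraic multiplicity four.
\end{lem}

\begin{proof}
If $\dot c\ne0$, then $\det\tM(\nu,0)=\nu^4/\gamma+O(\nu^6)$ and we are done.

Let $\dot c=0$. In the unknown $f$ the operator $\cL_0$ is $-\sJ^{-1}\sB$. Put $e_0:=(u,-v)$ and $e_1:=(\tau,-\cH\tau)$. Then $\sB e_0=\sJ f_0$ by Lemma \ref{lem:id}, and $\sB e_1=0$. So the span $\mathcal V$ of $f_0,f_1,e_0,e_1$ is invariant, contains the kernel, and lies in the generalized kernel.

By parity $(\sJ f_j,f_k)=0$. Moreover $(\sJ f_0,e_0)=1$ and $(\sJ f_0,e_1)=(k_0,\tau)=0$. By \eqref{uv} and \eqref{tau},
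$$(\sJ f_1,e_1)=(k_1+|D|\eta,\tau)-(\eta',\cH\tau)=(k_1,\tau)=-\dot I\ne0 .$$
Hence $\dim\mathcal V=4$, and the symplectic form $(\sJ\cdot,\cdot)$ is nondegenerate on $\mathcal V$. The symplectic complement of $\mathcal V$ in the generalized kernel is invariant and contains no eigenvector. It is therefore trivial.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:full}]
By Lemma \ref{lem:four} and analytic perturbation theory \cite{Ka}, there are four eigenvalues near $0$. They correspond to the roots of a monic quartic polynomial $\cP(\nu;\mu,s)$ whose coefficients are analytic near $(0,s_0)$.

When $\dot c(s)\ne0$, $\cP$ is the Weierstrass polynomial of $\det\tM$. Its coefficients are then real. Since $\det\tM=\mu\,m_{11}+O_4$ and $\det\tM(\nu,0)=\nu^4/\gamma+O(\nu^6)$, we have
\begin{equation}\label{P}
\cP=-\mu\,\big(\nu^2-5I\gamma\mu\nu+\beta\gamma\mu^2\big)+O_4 .
\end{equation}
The zeros of $\dot c$ are isolated. So the coefficients are real, and \eqref{P} holds, for all $s$ near $s_0$.

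It follows that $\mu^{-2}\cP(\sqrt\mu\,\xi)=\xi^4-\xi^2+O(\sqrt\mu)$. The simple roots $\xi=\pm1$ persist as real roots. They give $\lambda_0^\pm$.

Next, $-\mu^{-3}\cP(\mu\sigma)$ is analytic in $(\sigma,\mu,s)$, and at $\mu=0$ it equals
$$q_0(\sigma):=\sigma^2-5I\gamma\sigma+\beta\gamma .$$
By Rouch\'e's theorem and Cauchy's formula, its two bounded roots are those of a monic quadratic polynomial $q=q_0+\mu q_1+O(\mu^2)$. The coefficients of $q$ are real and analytic in $(\mu,s)$, and $\deg q_1\le1$.

We compute $q_1$ where $\dot c\ne0$. With the $m_{jk}$ evaluated at $(\sigma,1)$, formula \eqref{M} gives
$$-\gamma\mu^{-3}\det\tM(\mu\sigma,\mu)=(1+\mu\,m_{00})\,q_0+\mu\gamma\,m_{01}^2+O(\mu^2).$$
The left side is $q$ times a holomorphic factor that equals $1$ at $\mu=0$. Hence $q_1$ is the remainder of
$$\gamma\,m_{01}^2=\sigma^2/\gamma-3I\sigma+\tfrac94I^2\gamma$$
on division by $q_0$. That is,
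$$q_1=2I\sigma+\tfrac94I^2\gamma-\beta .$$
By continuity this holds also where $\dot c=0$. Completing the square, we find
$$q=\Big(\sigma-\frac52I\gamma+I\mu+r(\mu^2)\Big)^2+(\gamma-\mu)\Big(\beta-\frac{25}4I^2\gamma+I^2\mu\Big)+r(\mu^2).$$
Since $\lambda=\im\mu(\frac c2-\sigma)$ and $\beta=\frac{25}4I^2\gamma_*$, we obtain \eqref{lambda1} and \eqref{Delta}.
\end{proof}

\subsection{Critical points of the momentum}

\begin{lem}\label{lem:star}
A wave with $\dot I=0$ is Benjamin--Feir unstable.
\end{lem}

\begin{proof}
Here $\dot c\ne0$, and Proposition \ref{prop:M} applies with $1/\gamma=0$. Then $\det\tM(\nu,0)=O(\nu^6)$. This function is not identically zero, because the spectrum is discrete. So for small $\mu$ there are finitely many zeros near the origin, and at least six. They are given by Puiseux series in $\mu$. Each of them is either real for all small $\mu>0$, or non-real for all small $\mu>0$.

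Suppose that all are real. If one of them starts with $C\mu^e$, where $C\ne0$ and $e>0$, its continuation around $\mu=0$ is a zero that starts with $C\exp(2\pi\im e)\mu^e$. Both coefficients are real, so $2e$ is an integer. Thus every zero is $O(\sqrt\mu)$. By the Weierstrass preparation theorem, $\det\tM(\sqrt\mu\,\xi,\mu)=O(\mu^3)$ for each fixed $\xi$. But \eqref{M} and \eqref{m} give
$$\det\tM(\sqrt\mu\,\xi,\mu)=5I\xi(1-\xi^2)\mu^{5/2}+O(\mu^3),$$
a contradiction. Hence there is a pair of conjugate non-real zeros for every small $\mu>0$. One of them has $\Re\lambda=\Im\nu>0$.
\end{proof}

\subsection{Oblique modulations}

\begin{proof}[Proof of Theorem \ref{thm:obl}]
Let $\Lambda:=\sqrt{(D+\mu)^2+\ell^2}$ and $\Phi_0:=e^{y\Lambda}\phi$. Put $\varrho:=|z'|^2-1=O(e^y)$. The difference $\Phi-\Phi_0$ vanishes at $y=0$ and solves the equation in \eqref{N} with the source $\ell^2\varrho\Phi_0$. The energy estimate and Hardy's inequality give $\|(\Phi-\Phi_0)/y\|_{L^2}\le C\ell^2\|\phi\|_{L^2}$. By Green's formula,
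$$\big((N_{\mu,\ell}-\Lambda)\phi,\phi\big)=\ell^2\int_{-\infty}^0\av{\varrho\,\Phi\overline{\Phi_0}}\,dy=\ell^2\int_{-\infty}^0\av{\varrho\,|e^{y|D|}\phi|^2}\,dy+O(\kappa^3)\|\phi\|^2 .$$
On a mode $k\ne0$ the symbol of $\Lambda$ is $|k|+\mu\sgn k+\ell^2/(2|k|)+O(\kappa^3)$. On the zero mode it is $\kappa$. Hence, with a remainder measured as an operator on $L^2$,
$$N_{\mu,\ell}=|D|+\mu\sgn D+\kappa\Pi_0+\ell^2N_2+O(\kappa^3).$$
Here $N_2$ is bounded and self-adjoint, and $(N_2\phi,\phi)=\int_{-\infty}^0\av{|z'|^2|e^{y|D|}\phi|^2}\,dy$ when $\av\phi=0$. For $\phi=u-c$ this integral is $X$.

The proof of Proposition \ref{prop:M} now gives a matrix, Hermitian for real $\nu$, of the form
$$\tM=\begin{pmatrix}\kappa+m_{00}+O(\kappa^2)&m_{01}+O(\kappa^2)\\m_{01}+O(\kappa^2)&m_{11}+X\ell^2\end{pmatrix}+O\big(\kappa^3+\kappa^2|\nu|+|\nu|^4\big).$$
By Rouch\'e's theorem, $\det\tM$ has four zeros near the origin. As $\kappa\to0$, uniformly in $\vartheta$ and for bounded $\xi$ and $\sigma$,
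\begin{align*}
\gamma\kappa^{-2}\det\tM|_{\nu=\sqrt\kappa\,\xi}&\to\xi^4-\xi^2,\\
-\gamma\kappa^{-3}\det\tM|_{\nu=\kappa\sigma}&\to\sigma^2-5I\gamma\sigma\cos\vartheta+\gamma\big(\beta\cos^2\vartheta-X\sin^2\vartheta\big).
\end{align*}
These limits locate all four zeros. Since $\det\tM$ is real for real $\nu$, a simple real root of a limit gives a real zero. If $\gamma>\gamma_*$, the roots of the second limit are real and simple for every $\vartheta$.
\end{proof}

\subsection{Proof of the main results}

\begin{proof}[Proof of Theorem \ref{thm:crit}]
The case $\gamma=\infty$ is Lemma \ref{lem:star}. Otherwise Theorem \ref{thm:full} applies, and the answer depends on the sign of $\Delta$ for small $\mu>0$. By Lemma \ref{lem:beta} and \eqref{beta}, $\gamma_*>0$. We have $\Delta(0,s)=\frac{25}4\gamma(\gamma_*-\gamma)$, which decides all cases with $\gamma\ne0,\gamma_*$. In the two remaining cases,
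\begin{equation}\label{ends}
\Delta=-\tfrac{25}4\gamma_*\mu+O(\mu^2)\ \ \text{if }\gamma=0,\qquad
\Delta=\gamma_*\mu+O(\mu^2)\ \ \text{if }\gamma=\gamma_* .
\end{equation}
So the first is stable and the second is unstable.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:rec}]
We have $\gamma=\tan\Theta$. Consider the increasing list of analytic functions of $s$
$$\arctan\gamma_*<\tfrac\pi2<\pi<\pi+\arctan\gamma_*<\tfrac{3\pi}2<2\pi<\dots$$
As $s\to0$ we have $\Theta\to\pi/4$ and $\gamma_*=4\beta/(25I^2)\to\infty$. So $\Theta$ starts below the first function. By Proposition \ref{prop:branch}, it exceeds each of them at arbitrarily large $s$.

We define $b_0,d_0,a_1,b_1,d_1,\dots$ in turn. Each is the first point after the preceding one at which the difference between $\Theta$ and the next function of the list changes sign from negative to positive. These points exist by analyticity. They tend to infinity because $\Theta$ does along them.

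At $a_j$ the function $\gamma$ changes sign from negative to positive, and $\dot I\ne0$. So $\dot c$ changes sign, and the waves just before $a_j$ are stable. By \eqref{Delta}, \eqref{ends} and the implicit function theorem, near $(0,a_j)$ we have
$$\Delta=\tfrac{25}4\gamma_*\big(\underline\mu(s)-\mu\big)\big(1+O(|\gamma|+\mu)\big),\qquad\underline\mu=\gamma+O(\gamma^2).$$
With \eqref{lambda1} this gives \eqref{eight}. On $[0,\underline\mu]$ the common imaginary part of $\lambda_1^\pm$ is strictly increasing. Their real parts are opposite and vanish only at the endpoints. So they trace a simple closed loop through the origin, and negative $\mu$ gives the conjugate loop. This proves (i).

At $b_j$ the difference $\gamma-\gamma_*$ changes sign from negative to positive. Theorem \ref{thm:crit} gives the change of stability. Near $(0,b_j)$ we have $\pa_\mu\Delta>0$, and $\Delta$ vanishes on a curve $\mu=\frac{25}4(\gamma-\gamma_*)(1+o(1))$. This proves (ii).

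At $d_j$ both $\dot I$ and $\dot E=c\dot I$ change sign. The wave at $d_j$ has $\gamma=\infty$, while the other waves near it have $\gamma_*<|\gamma|<\infty$. Theorem \ref{thm:crit} gives (iii).
\end{proof}

\appendix

\section{Proof of Lemma \ref{lem:beta}}\label{app}

Put $\mathsf a:=|U|^2Q$. By \eqref{A}, $\mathsf a=1+|D|\eta+\Re(\bar U|D|U)$. By \eqref{bern}, $|D|\eta=-\frac12|D|(|U|^2)$. The integral formula for $|D|$ then gives the periodic form of Wu's identity \cite{Wu},
$$\mathsf a(x)=1+\frac1{8\pi}\int_0^{2\pi}\frac{|U(x)-U(x')|^2}{\sin^2\frac{x-x'}2}\,dx' .$$
We have $\av U=c$ and $\av{|U-c|^2}=\av{|U|^2}-c^2=2J$. Bounding the sine by $1$, we get
$$\mathsf a\ge1+\tfrac14\av{|U-c|^2}=1+\tfrac12J .$$
In particular $Q>0$.

By \eqref{uv}, the equation $Av=0$ reads
\begin{equation}\label{mono}
c\,u'=-\mathsf a\,\eta' .
\end{equation}
Let $\eta_1$ be the coefficient of $\cos x$ in $\eta$. It is positive, because $-\eta'\sin x\ge0$. Since $U=c/z'$, the coefficient of $\cos x$ in $u$ is $-c\eta_1$. We multiply \eqref{mono} by $\sin x$ and take means. This gives
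\begin{equation}\label{c1}
c^2\ge1+\tfrac12J .
\end{equation}

By \eqref{mono}, $u$ increases on $(0,\pi)$, so $0<U(0)<c$. On the same interval
$$\tfrac12\big(|U-c|^2\big)'=-\eta'-cu'=(\mathsf a-1)\eta'\le0 .$$
Hence $|U-c|\le c-U(0)<c$ on the real line, and
\begin{equation}\label{c2}
c^2>2J .
\end{equation}
Adding \eqref{c1} and one quarter of \eqref{c2} gives $\frac54c^2>1+J$. Finally,
$$\av{\eta^2}\le\av\eta^2+\av{\eta|D|\eta}=J(1+J)<\tfrac54c^2J=\tfrac54cI .$$
By \eqref{beta}, this says that $\beta>0$.\qed

\end{document}
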